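\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\begin{document}

\title{Bulk universality of $\beta$-ensembles without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the local statistics of log-gases on the line and on the circle at any inverse temperature $\beta>0$. The main result is that the rescaled particles near a fixed bulk point converge to the $\Sine$ process, in total variation on bounded sets. The potential need only be continuous, and the reference measure may be rough: apart from a weak global positivity assumption, the conditions on it and on the equilibrium measure concern one neighborhood of that point. In particular, for every measure in the Szeg\H o class on the circle, the gaps near almost every point are asymptotically those of the circular $\beta$-ensemble. This extends to all $\beta$ the universality theorems of Lubinsky, Findley and Totik for $\beta=2$. The proof combines integral inequalities for the characteristic polynomial with a uniqueness theorem for the infinite log-gas.
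\end{abstract}

\maketitle

\section{Introduction}

A basic question about a log-gas is whether the spacings between its particles depend on anything other than the inverse temperature $\beta$. The reference model is the circular $\beta$-ensemble (C$\beta$E). Its local limit is the $\Sine$ process \cite{KS}, which is also the bulk limit of the Gaussian $\beta$-ensemble \cite{VV,Na}. Its smallest gaps were described by Ben Arous--Bourgade \cite{BB} for $\beta=2$ and by Feng--Wei \cite{FW} for all positive integers $\beta$. Feng and Wei work with the joint density in place of a determinantal structure, and they point to more general ensembles as the next step. Here we ask how general the one-body weight can be if the gaps are still to follow the law of C$\beta$E.

For $\beta=2$ the answer is that no smoothness is needed. After the work of Pastur--Shcherbina \cite{PS} and Deift et al.\ \cite{DKMVZ} on smooth potentials, Lubinsky \cite{Lu} proved that, for a globally regular measure, continuity of the weight at the given point suffices. Findley \cite{Fi} and Totik \cite{To} obtained universality almost everywhere under a local Szeg\H o condition. See \cite{LL} for varying weights and \cite{ELS} for a later approach. All of these proofs rest on orthogonal polynomials.

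For general $\beta$, bulk universality was proved by Bourgade--Erd\H os--Yau \cite{BEY1,BEY2}, and developed further by Erd\H os--Yau \cite{EY}, Shcherbina \cite{Sh}, Bekerman--Figalli--Guionnet \cite{BFG}, Bekerman \cite{Be} and Landon--Sosoe--Yau \cite{LSY}. These results require several derivatives of the potential, together with global assumptions on the equilibrium measure, such as square root behavior at its edges. The variational approach \cite{LS,EHL,Pe} also needs regularity, and it describes statistics averaged over the base point.

In this paper we remove the smoothness and the structural assumptions for every $\beta>0$, at a fixed point and without averaging. As far as we know, the results are new for every $\beta\neq2$, including $\beta=1$ and $\beta=4$.

\subsection{Main results}
Let $\Sigma\subseteq\R$ be a finite union of nondegenerate closed intervals, possibly $\R$ itself, and let $V:\Sigma\to\R$ be continuous. Let $\mu=w\,dx+\mu_s$ be a locally finite measure on $\Sigma$, with singular part $\mu_s$ and with $w>0$ almost everywhere on $\Sigma$. If $\Sigma$ is unbounded, we assume that $V(x)/\log|x|\to\infty$ as $|x|\to\infty$ and that $\mu([-r,r])$ grows at most polynomially. The $\beta$-ensemble is the probability measure proportional to
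\begin{equation}\label{line}
\prod_{j<l}|\lambda_j-\lambda_l|^\beta\prod_{j=1}^n e^{-\beta nV(\lambda_j)}\mu(d\lambda_j).
\end{equation}
Its equilibrium measure $\nu$ minimizes $-\iint\log|x-y|\,d\nu\,d\nu+2\int V d\nu$ among probability measures on $\Sigma$.

We call $E$ a \emph{Szeg\H o point} of $\mu$ if $0<w(E)<\infty$ and
\begin{equation}\label{szego}
\mu_s([E-r,E+r])+\int_{E-r}^{E+r}\Big(|w(t)-w(E)|+\Big|\log\frac{w(t)}{w(E)}\Big|\Big)dt=o(r),\qquad r\to0.
\end{equation}
This holds if $\mu$ is absolutely continuous near $E$ and $w$ is positive and continuous at $E$. It also holds at almost every point of any interval on which $\log w$ is integrable.

We normalize $\Sine$ to have intensity one. Point processes are said to converge \emph{locally in total variation} if the laws of their restrictions to each bounded interval converge in total variation.

\begin{thm}\label{thm1}
Let $\beta>0$. Suppose that, near $E$, the measure $\nu$ has a density $\rho$ bounded above and below by positive constants. Suppose that $E$ is a Lebesgue point of $\rho$ and a Szeg\H o point of $\mu$. Then under \eqref{line},
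$$\sum_{j=1}^n\delta_{n\rho(E)(\lambda_j-E)}\longrightarrow\Sine$$
locally in total variation as $n\to\infty$.
\end{thm}

For example, if $\mu$ is Lebesgue measure on $\R$, the theorem applies to every continuous confining $V$, at every point where the equilibrium density is continuous and positive. Nothing is assumed about the number of cuts, the edges, or critical points elsewhere. On the circle we have the following.

\begin{thm}\label{thm2}
Let $\beta>0$, and let $\mu=w\,d\theta+\mu_s$ be a finite measure on $\R/2\pi\mathbb Z$ with $w>0$ almost everywhere. Let $\theta_1,\dots,\theta_n$ have law proportional to
\begin{equation}\label{circle}
\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^\beta\prod_{j=1}^n\mu(d\theta_j).
\end{equation}
At every Szeg\H o point $E$ of $\mu$, the process $\sum_j\delta_{n(\theta_j-E)/2\pi}$, with $\theta_j-E\in(-\pi,\pi]$, converges locally in total variation to $\Sine$. In particular, if $\int\log w\,d\theta>-\infty$, this holds for almost every $E$.
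\end{thm}

\begin{cor}\label{cor}
In the setting of either theorem, fix $k\geq1$. The joint law of the first $k$ rescaled gaps to the right of $E$ converges in total variation to the same limit as for C$\beta$E. The rescaled $k$-point correlation measure converges to that of $\Sine$ in total variation on compact sets.
\end{cor}

\subsection{The infinite log-gas}
We identify a configuration $X$ with its counting measure. Its discrepancy is $D(t)=X((0,t])-t$ for $t\geq0$ and $D(t)=-X((t,0])-t$ for $t<0$. Consider the following properties of a point process $X$ on $\R$.
\begin{itemize}
\item[(G1)] $\sup_x\E\,X([x,x+1])^2<\infty$.
\item[(G2)] For some $\alpha\in(0,1/2)$, almost surely $\sup_t|D(t)|/(1+|t|)^\alpha<\infty$.
\item[(G3)] For every $J=(-R,R)$, given the points outside $J$ and given $X(J)=k$, the points in $J$ have density proportional to
$$\prod_{j<l}|s_j-s_l|^\beta\prod_{j=1}^k\ \prod_{y\in X\setminus J}\Big|1-\frac{s_j}y\Big|^\beta .$$
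\end{itemize}
Infinite sums and products over a configuration are always understood as limits over $|y|\leq R'$ with $R'\to\infty$. In (G3) the limit exists by (G2) and integration by parts. Property (G3) is the canonical Dobrushin--Lanford--Ruelle (DLR) equation, which was established for $\Sine$ by Dereudre--Hardy--Lebl\'e--Ma\"\i da \cite{DHLM}.

\begin{thm}\label{thm3}
For every $\beta>0$, $\Sine$ is the only point process satisfying \textup{(G1)--(G3)}.
\end{thm}

Translation invariance is not assumed here, and this is what allows us to work at a fixed point $E$. The closest earlier results are the uniqueness of the stationary free energy minimizer, due to Erbar--Huesmann--Lebl\'e \cite{EHL}, and the recent DLR variational principle of Chabredier--Lebl\'e \cite{CL}. For rational $\beta$, Bourgade--Huang \cite{BH} characterize $\Sine$ by loop equations. Our proof uses none of these results.

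\subsection{Strategy and key lemmas}
We work throughout in microscopic coordinates. Let $\sigma_n$ be a positive measure on $\R$ of mass $n-1$ with $\int\log(2+|t|)\,\sigma_n(dt)<\infty$, and put $U_n(z)=\int\log|z-t|\,\sigma_n(dt)$. Let $\omega_n$ be a finite measure on $\R$ whose absolutely continuous part has density $w_n$. Let $X_n=\sum_j\delta_{x_j}$, where $(x_1,\dots,x_n)$ has law
\begin{equation}\label{model}
\frac1{Z_n}\prod_{j<l}|x_j-x_l|^\beta\prod_{j=1}^ne^{-\beta U_n(x_j)}\omega_n(dx_j).
\end{equation}
Write $\omega_n^\sharp=\omega_n+\log^+(1/w_n)\,dx$. We assume that there are $K\geq1$, $\delta>0$ and $\varepsilon_n\to0$ such that the following hold for large $n$.
\begin{itemize}
\item[(A1)] On $[-\delta n,\delta n]$, $\sigma_n$ has a density with values in $[1/K,K]$. This density tends to $1$ in $L^1_{\rm loc}(\R)$.
\item[(A2)] $\omega_n^\sharp([-r,r])\leq Kr$ for $1\leq r\leq\delta n$. On every bounded interval, $\omega_n$ tends to Lebesgue measure in total variation and $\log^+(1/w_n)\to0$ in $L^1$.
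\item[(A3)] $\omega_n(\R)\leq e^{\varepsilon_nn}$, and $U_n(t+i)-U_n(t)\leq\varepsilon_nn$ for all real $t$. Every polynomial $p$ of degree $n-1$ with only real zeros satisfies
\begin{equation}\label{BM}
\sup_\R|p|^\beta e^{-\beta U_n}\leq e^{\varepsilon_nn}\int|p|^\beta e^{-\beta U_n}d\omega_n .
\end{equation}
\end{itemize}
Inequality \eqref{BM} is a Bernstein--Markov property, and it is the only place where the global assumption $w>0$ enters. By (A3), $(1+|t|)^{n-1}e^{-U_n(t)}$ is bounded, so $Z_n<\infty$.

\begin{lem}\label{lemred}
The rescaled process in Theorem \ref{thm1} is of the form \eqref{model} with \textup{(A1)--(A3)}. The same is true in Theorem \ref{thm2} after a stereographic projection.
\end{lem}

From now on $C,c>0$ depend only on $\beta,K,\delta$, the constants $C_q$ may also depend on $q$, and $n$ is large. If we move the origin to a fixed $x\in\R$, then (A1)--(A3) still hold for $n\geq n_0(x)$, with $2K+3$ and $\delta/2$ in place of $K$ and $\delta$. For (A2), use the bound on $[-2r,2r]$ when $r\geq|x|$, and the local convergence when $r\leq|x|$. Hence \emph{an estimate at the origin holds at every fixed point $x$ for large $n$, with constants independent of $x$.}

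Since the weight cannot be differentiated, the loop equations are not available. We start instead from the device used in \cite{FW}: when the other particles are frozen, the density of one particle is the $\beta$-th power of the modulus of a polynomial. We move this particle into the upper half-plane, where the repulsion from its neighbors turns into a gain, and bring it back with the Poisson integral. This gives an upper bound on the density.

\begin{lem}\label{lemup}
We have $\E X_n([-r,r])\leq Cr$ for all $r\geq1$. For every $x\in\R$ and every bounded interval $B$,
$$\limsup_{n\to\infty}\E e^{cX_n([x-1,x+1])}\leq C,\qquad\limsup_{n\to\infty}\E X_n(B)\leq C|B| .$$
\end{lem}

Next, Lagrange interpolation at the particles shows that the electric potential fluctuates only logarithmically. This yields a local law down to the microscopic scale. We write $\|\cdot\|_q$ for the norm in $L^q(\mathbb P)$.

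\begin{lem}\label{lemlaw}
Let $f_n(z)=\sum_j(z-x_j)^{-1}-\int(z-t)^{-1}\sigma_n(dt)$. For $q\geq1$, $x\in\R$ and $y\geq2$,
$$\limsup_{n\to\infty}\|f_n(x+iy)\|_q\leq C_q\frac{\log y}y .$$
\end{lem}

These two estimates are enough to pass to the limit.

\begin{lem}\label{lemlim}
Every subsequence of $(X_n)$ has a further subsequence that converges locally in total variation to a process satisfying \textup{(G1)--(G3)}.
\end{lem}

It remains to show that the limit is unique, which we do in two steps.

\begin{lem}\label{lemtr}
A process satisfying \textup{(G1)--(G3)} is translation invariant.
\end{lem}

\begin{lem}\label{lemuniq}
Any two processes satisfying \textup{(G1)--(G3)} have the same law.
\end{lem}

Several ingredients have earlier sources. Identities for random Lagrange polynomials were used for planar Coulomb gases by Ameur \cite{Am}, and Thoma \cite{Th} obtained overcrowding bounds by displacing particles. The test polynomials of \S\ref{seclaw} come from the standard discretization of a potential \cite{ST}. Lemma \ref{lemtr} is a Mermin--Wagner argument in the form due to Pfister \cite{Pf}; Lebl\'e \cite{Le} proved translation invariance for the planar gas by an argument of this type. Lemma \ref{lemuniq} uses the convexity of the energy in the gaps, as in \cite{BEY1,EHL}, and Maurey's way of deriving concentration from the Pr\'ekopa--Leindler inequality \cite{Ma}.

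We finally note the limits of the method. It gives no rate of convergence. It does not treat the edges of the spectrum, or extreme gaps over macroscopic intervals, since these are not determined by the limit on bounded windows in the bulk.

\section{Proof of Lemma \ref{lemred}}

\subsection{The line}
Put $U(z)=\int\log|z-t|\,\nu(dt)$. Since $V$ is continuous and $\Sigma$ is regular for the Dirichlet problem, the following facts hold \cite[Theorems I.1.3 and I.5.1]{ST}. The support of $\nu$ is compact, $U$ is continuous on $\mathbb C$, and there is a constant $F$ such that $Q=V-U-F$ is nonnegative on $\Sigma$ and vanishes on $\supp\nu$. Therefore
$$e^{-\beta nV}\mu=e^{-\beta nF}e^{-\beta(n-1)U}\mu_n,\qquad\mu_n=e^{-\beta U-\beta nQ}\mu .$$
The total mass of $\mu_n$ is bounded for large $n$, by the growth assumptions. Near $E$ we have $Q=0$, so there $\mu_n=e^{-\beta U}\mu$, and $E$ is a Szeg\H o point of this measure.

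Let $\sigma_n$ be the image of $(n-1)\nu$ under $\lambda\mapsto n\rho(E)(\lambda-E)$. Let $\omega_n$ be the image of $\mu_n$, multiplied by $n\rho(E)e^{\beta U(E)}/w(E)$. Then (A1) follows from the assumptions on $\rho$, and (A2) follows from \eqref{szego}. Since $U$ is uniformly continuous,
$$m(\eta):=\sup_{t\in\R}\big(U(t+i\eta)-U(t)\big)\to0\qquad(\eta\to0),$$
so the first two bounds in (A3) hold.

We check \eqref{BM} in the original coordinates. The function $v=\log|p|-(n-1)U$ is subharmonic off $\supp\nu$, including at infinity. So it attains its maximum at some $x_0\in\supp\nu$, and we normalize $v(x_0)=0$. As $p$ has real zeros, $|p(x_0+i\eta)|\geq|p(x_0)|$, and hence $v(x_0+i\eta)\geq-nm(\eta)$.

In the upper half-plane $v$ is the Poisson integral of its boundary values, which are nonpositive. Thus the set $\{t\in\R:v(t)<-10nm(\eta)\}$ has harmonic measure at most $1/10$ from $x_0+i\eta$. For small $\eta$, the set $\Sigma\cap[x_0-10\eta,x_0+10\eta]$ has harmonic measure at least $2/5$. It therefore contains a set $B$ of Lebesgue measure at least $\eta/2$ on which $v\geq-10nm(\eta)$. Since $w>0$ almost everywhere, $\mu(B)\geq c(\eta)>0$. Since $Q(x_0)=0$, we have $Q\leq m_1(\eta)$ on $B$, where $m_1(\eta)\to0$ uniformly in $x_0$. Hence
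$$\int e^{\beta v}d\mu_n\geq c'(\eta)\,e^{-\beta n(10m(\eta)+m_1(\eta))}.$$
As $\eta$ is arbitrary, \eqref{BM} follows.

\subsection{The circle}
Rotate so that $\pi$ is neither $E$ nor an atom of $\mu$, and put $\lambda=\tan(\theta/2)$. Then
$$|e^{i\theta}-e^{i\theta'}|=\frac{2|\lambda-\lambda'|}{|\lambda+i|\,|\lambda'+i|}.$$
On the closed upper half-plane, $U(z)=\log|z+i|$ is the potential of the Cauchy distribution $\nu$, which is the image of $d\theta/2\pi$. So \eqref{circle} becomes the log-gas with one-body weight $e^{-\beta(n-1)U}$ times the image of $\mu$. We rescale around $\tan(E/2)$ as before, and only \eqref{BM} needs a new argument.

Up to a constant factor, $|p|e^{-(n-1)U}=|g(e^{i\theta})|$, where $g$ has degree $n-1$ and all its zeros lie on the unit circle. Normalize $\max_{|\zeta|=1}|g|=|g(\zeta_0)|=1$, with $|\zeta_0|=1$. For $|\zeta|=1$ and $0<r<1$ we have $|r\zeta_0-\zeta|^2\geq r|\zeta_0-\zeta|^2$, so $\log|g(r\zeta_0)|\geq\frac n2\log r$. By the Poisson formula in the disc, the set where $|g|\geq r^n$ has harmonic measure at least $1/2$ from $r\zeta_0$. Its Lebesgue measure, and hence its $\mu$-measure, is bounded below in terms of $r$. Letting $r\to1$ gives \eqref{BM}.\qed

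\section{Integral inequalities}\label{secint}

Put $L=\delta n/4$, and let $P_z(t)=\operatorname{Im}z/(\pi|z-t|^2)$ be the Poisson kernel. By (A1), for $|t|\leq3L$ and $0<y\leq L$,
\begin{equation}\label{Ubound}
U_n(t+iy)-U_n(t)=\frac12\int\log\Big(1+\frac{y^2}{(t-s)^2}\Big)\sigma_n(ds)\leq\pi Ky+\frac{ny^2}{2L^2}\leq Cy .
\end{equation}

\subsection{Moving one particle}
The potential seen by the $j$-th particle is
$$u_j(z)=\sum_{l\neq j}\log|z-x_l|-U_n(z).$$
For $\operatorname{Im}z\geq0$ define
$$G(z)=\frac n{Z_n}\int e^{\beta u_n(z)}\,d\Pi,\qquad d\Pi=\prod_{j<l\leq n-1}|x_j-x_l|^\beta\prod_{j=1}^{n-1}e^{-\beta U_n(x_j)}\omega_n(dx_j).$$
The law \eqref{model} is $Z_n^{-1}e^{\beta u_n(x_n)}\,d\Pi\,\omega_n(dx_n)$, so $G\omega_n$ is the intensity measure of $X_n$.

\begin{lem}\label{lemG}
For Borel functions $f\geq0$ and $\zeta$ on $\R$ with $\operatorname{Im}\zeta\geq0$,
\begin{equation}\label{swap}
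\E\sum_jf(x_j)\,e^{\beta(u_j(\zeta(x_j))-u_j(x_j))}\leq\int f(t)\,G(\zeta(t))\,\omega_n(dt).
\end{equation}
For $\operatorname{Im}z>0$,
\begin{equation}\label{jensen}
\log G(z)\leq\int P_z(t)\log(1+G(t))\,dt .
\end{equation}
After enlarging $\varepsilon_n\to0$, we have $n+G\leq e^{\varepsilon_nn}$ on the closed upper half-plane.
\end{lem}

\begin{proof}
By symmetry, the left side of \eqref{swap} is $n$ times the term $j=n$. In that term the factor $e^{-\beta u_n(x_n)}$ cancels against the density wherever the density is nonzero. This proves \eqref{swap}.

Integrating \eqref{BM} against $\Pi$ gives $G\leq ne^{\varepsilon_nn}$ on $\R$. For real $a$ we have $\log|z-a|=\int P_z(t)\log|t-a|\,dt$, and so $u_n(z)=\int P_zu_n$. By Jensen's inequality,
$$e^{\beta u_n(z)}\leq\exp\Big(\int P_z\log(1+G)\Big)\int P_z(t)\frac{e^{\beta u_n(t)}}{1+G(t)}\,dt .$$
When we integrate against $n\,d\Pi/Z_n$, the last integral becomes $\int P_z\,G/(1+G)\leq1$. This proves \eqref{jensen}, and the final assertion follows.
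\end{proof}

\subsection{Proof of Lemma \ref{lemup}}
Let $M=\sup_{r\geq1}r^{-1}\E X_n([-r,r])$, which is at most $n$. Take $1\leq y\leq L$ and $z=t+iy$ with $|t|\leq y$, so that $P_z(s)\leq Cy/(s^2+y^2)$. The region $|s|>4L$ contributes at most $Cy\varepsilon_nn/L\leq Cy$ to \eqref{jensen}. On $|s|\leq4L$ we use
\begin{equation}\label{split}
\log(1+G)\leq\log(1+Gw_n)+\log^+(1/w_n).
\end{equation}
The second term contributes at most $C$, by (A2). By concavity, the first contributes at most $\log(1+\int P_z\,G\,d\omega_n)\leq\log(1+CM)$. Thus
\begin{equation}\label{Gbound}
G(t+iy)\leq C(1+M)e^{Cy},\qquad|t|\leq y,\quad 1\leq y\leq L.
\end{equation}

Let $N=X_n([-y,y])$. If $|x_j|\leq y$, then by \eqref{Ubound},
$$u_j(x_j+iy)-u_j(x_j)\geq\frac12\sum_{l\neq j}\log\Big(1+\frac{y^2}{(x_j-x_l)^2}\Big)-Cy\geq\frac{N-1}2\log\frac54-Cy .$$
Apply \eqref{swap} with $f=\mathbf 1_{[-y,y]}$ and $\zeta(t)=t+iy$. Together with \eqref{Gbound} and (A2), this gives
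\begin{equation}\label{expN}
\E e^{cN}\leq C(1+M)e^{Cy}.
\end{equation}
By Jensen's inequality, $y^{-1}\E N\leq C+C\log(1+M)$ for $1\leq y\leq L$. For $r\geq L$ we have trivially $r^{-1}\E X_n([-r,r])\leq4/\delta$. Hence $M\leq C+C\log(1+M)$, which forces $M\leq C$.

Now \eqref{expN} with $y=1$ gives the exponential moment at the origin. Since $|t-x_l|\leq|t+i-x_l|$, the bounds \eqref{Ubound} and \eqref{Gbound} give $G(t)\leq CG(t+i)\leq C$ for $|t|\leq1$. Moving the origin, and using $\omega_n(B)\to|B|$, we obtain the remaining assertions.\qed

\section{Proof of Lemma \ref{lemlaw}}\label{seclaw}

Let $P(z)=\prod_{j=1}^n(z-x_j)$ and $u(z)=\log|P(z)|-U_n(z)$, and put $\kappa=\min(1,\beta)$. We will bound the increments of $u$ along the line $\operatorname{Im}z=1$.

\subsection{Test polynomials}
\begin{lem}\label{lempoly}
Let $\tau$ be a measure with $0\leq\tau\leq\sigma_n$, and let $T(z)=\int\log|z-s|\,\tau(ds)$. There is a polynomial $g$ of degree at most $n-1$ with real zeros such that $v=\log|g|-U_n$ satisfies, for all real $t$ and $x$,
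\begin{equation}\label{vbound}
v(t)-v(x+i)\leq4\log(1+|t-x|)+\big(U_n(t+i)-U_n(t)\big)-\big(T(t+i)-T(x+i)\big).
\end{equation}
\end{lem}

\begin{proof}
Let $H(s)=(\sigma_n-\tau)((-\infty,s])$. Place the zeros of $g$ at the jumps of $\lfloor H\rfloor$, with multiplicity. The function $k(s)=\log|t+i-s|-\log|x+i-s|$ vanishes at $\pm\infty$ and satisfies $|k|\leq\log(1+|t-x|)$. For $t\neq x$ it has two critical points, the roots of $(s-t)(s-x)=1$. Integration by parts therefore gives
$$\Big|\int k\,d(\lfloor H\rfloor-H)\Big|\leq\int|k'|\,ds\leq4\log(1+|t-x|).$$
The integral on the left is the increment of $\log|g|-U_n+T$ from $x+i$ to $t+i$. It remains to use $|g(t)|\leq|g(t+i)|$.
\end{proof}

Let $\tau_{x,r}$ have density $1/(2K)$ on $[x-r,x+r]$, and let $T_{x,r}$ be its potential. Fix $A=K(4+2/\kappa)$. Uniformly in $t,x\in\R$,
\begin{equation}\label{TA}
T_{x,A}(t+i)=(4+2/\kappa)\log(1+|t-x|)+O(1).
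\end{equation}
Direct integration gives $T_{x,L}(t)-T_{x,L}(x)=\frac L{2K}\varphi(|t-x|/L)$, where
$$\varphi(s)=(1+s)\log(1+s)+(1-s)\log|1-s|$$
is increasing on $[0,\infty)$ and $\varphi(0)=0$. Also $0\leq T_{x,L}(t+i)-T_{x,L}(t)\leq\pi/(2K)$. Thus
\begin{equation}\label{TL}
T_{x,L}(t+i)-T_{x,L}(x+i)\geq cn\,\mathbf 1_{\{|t-x|>L\}}-C .
\end{equation}

\subsection{Increments of the potential}
Let $\mathfrak m$ be the restriction of $G\omega_n+\omega_n^\sharp$ to $[-4L,4L]$, and put
$$Y(x)=1+\int\frac{\mathfrak m(ds)}{1+(s-x)^2}.$$
By (A2) and Lemma \ref{lemup}, $\mathfrak m([-r,r])\leq Cr$ for $r\geq1$. Using the semigroup property of the Poisson kernel, we deduce
\begin{equation}\label{Ybound}
Y(0)\leq C,\qquad\int\frac{Y(t)}{t^2+y^2}\,dt\leq\frac Cy\quad(y\geq1).
\end{equation}
By \eqref{jensen}, \eqref{split} and $\log(1+Gw_n)\leq Gw_n$, we also have
\begin{equation}\label{GY}
\log G(x+i)\leq CY(x),\qquad|x|\leq L .
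\end{equation}

\begin{lem}\label{leminc}
For every $q\geq1$,
$$\|u(x+i)-u(i)\|_q\leq\begin{cases}C_q\big(\log(2+|x|)+Y(x)\big),&|x|\leq L,\\ C_q\big(\log(2+|x|)+\varepsilon_nn\big),&x\in\R.\end{cases}$$
\end{lem}

\begin{proof}
Let $z=x+i$ and $z'=x'+i$, and let $g,v$ be as in Lemma \ref{lempoly}. The particles are almost surely distinct, so Lagrange interpolation gives
$$\frac{g(z)}{P(z)}=\sum_j\frac{g(x_j)}{P'(x_j)(z-x_j)} .$$
We have $|P'(x_j)|=e^{u_j(x_j)+U_n(x_j)}$ and $u(z')=u_j(z')+\log|z'-x_j|$. Moreover $|z'-x_j|/|z-x_j|\leq1+|x-x'|$. Therefore
$$e^{u(z')-u(z)}\leq(1+|x-x'|)\sum_je^{v(x_j)-v(z)}\,b_j,\qquad b_j=e^{u_j(z')-u_j(x_j)}.$$
Raise this to the power $\kappa\leq1$, use $b_j^\kappa\leq1+b_j^\beta$, and apply \eqref{swap} with $\zeta\equiv z'$. We obtain
\begin{equation}\label{key}
\E e^{\kappa(u(z')-u(z))}\leq(1+|x-x'|)^\kappa\int e^{\kappa(v(t)-v(z))}\big(G(t)+G(z')\big)\omega_n(dt).
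\end{equation}

First let $|x|\leq L$ and take $\tau=\tau_{x,A}+\tau_{x,L}$, which is at most $\sigma_n$ by (A1). If $|t-x|\leq L$, then \eqref{Ubound} and \eqref{vbound}--\eqref{TL} give
$$e^{\kappa(v(t)-v(z))}\leq C(1+|t-x|)^{-2}.$$
If $|t-x|>L$, we use (A3) in place of \eqref{Ubound} and get $e^{\kappa(v(t)-v(z))}\leq e^{-cn}$. The integral in \eqref{key} over this second region is at most $e^{-cn}(n+e^{2\varepsilon_nn})\leq C$. Hence
\begin{equation}\label{near}
\E e^{\kappa(u(x'+i)-u(x+i))}\leq C(1+|x-x'|)^\kappa\,Y(x)\big(1+G(x'+i)\big),\qquad|x|\leq L,\ x'\in\R.
\end{equation}

Next let $x$ be arbitrary and take $\tau=\tau_{0,A}$. By \eqref{vbound}, \eqref{TA} and (A3), we have $v(t)-v(z)\leq\varepsilon_nn+C\log(2+|x|)$ for all real $t$. So \eqref{key} with $x'=0$ gives
\begin{equation}\label{far}
\E e^{\kappa(u(i)-u(x+i))}\leq e^{C\varepsilon_nn}(2+|x|)^C .
\end{equation}

For any random variable $W$, the bound $\E e^{\kappa|W|}\leq B$ implies $\|W\|_q\leq C_q(1+\log B)$. The first estimate of the lemma now follows from \eqref{near} for the pairs $(x,0)$ and $(0,x)$, together with \eqref{Ybound} and \eqref{GY}. The second follows from \eqref{far} and from \eqref{near} for the pair $(0,x)$, since $G\leq e^{\varepsilon_nn}$.
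\end{proof}

\subsection{The local law}
For real $a$ and $\operatorname{Im}z>1$, Cauchy's formula gives
$$\frac1{z-a}=\frac1{\pi i}\int\frac{\log|t+i-a|}{(z-i-t)^2}\,dt,\qquad\int\frac{dt}{(z-i-t)^2}=0 .$$
Integrating in $a$ against $X_n-\sigma_n$, we find
$$f_n(iy)=\frac1{\pi i}\int\frac{u(t+i)-u(i)}{(iy-i-t)^2}\,dt .$$
For $y\geq2$, Minkowski's inequality and Lemma \ref{leminc} yield
$$\|f_n(iy)\|_q\leq C_q\int\frac{\log(2+|t|)+Y(t)}{t^2+y^2}\,dt+C_q\int_{|t|>L}\frac{\varepsilon_nn}{t^2}\,dt\leq C_q\Big(\frac{\log y}y+\varepsilon_n\Big).$$
Moving the origin to $x$ completes the proof of Lemma \ref{lemlaw}.\qed

\section{Proof of Lemma \ref{lemlim}}

\subsection{Tightness}
For $R\geq1$, (A1) and Lemma \ref{lemup} give
\begin{equation}\label{tails}
\int_{|t|>R}\frac{\sigma_n(dt)}{t^2}\leq\frac{2K}R+\frac1{\delta^2n},\qquad\E\sum_{|x_j|>R}\frac1{x_j^2}\leq\frac CR .
\end{equation}
Put $h_n=-\int t(1+t^2)^{-1}\sigma_n(dt)$. The density of $\sigma_n$ tends to $1$ in $L^2_{\rm loc}$. Hence, by \eqref{tails}, we may replace $\sigma_n$ by Lebesgue measure in the limit in the following two integrals, whose integrands are $O(t^{-2})$ at infinity:
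\begin{align}
\int\frac{\sigma_n(dt)}{z-t}-h_n&=\int\Big(\frac1{z-t}+\frac t{1+t^2}\Big)\sigma_n(dt)\to-i\pi,\label{lin1}\\
U_n(s)-U_n(0)-h_ns&=\int\Big(\log\Big|1-\frac st\Big|+\frac{st}{1+t^2}\Big)\sigma_n(dt)\to0 .\label{lin2}
\end{align}
Here $\operatorname{Im}z>0$, and \eqref{lin2} holds locally uniformly in $s\in\R$.

Let $a_n=-\sum_jx_j/(1+x_j^2)-h_n$. By \eqref{lin1},
$$S_n(z):=a_n+\sum_j\Big(\frac1{z-x_j}+\frac{x_j}{1+x_j^2}\Big)=f_n(z)-i\pi+o(1).$$
Lemma \ref{lemup} shows that $X_n$ is tight in the vague topology. Lemma \ref{lemlaw} at $z=2i$ then shows that $a_n$ is tight. Passing to a subsequence and using Skorokhod's representation, we may assume that $(X_n,a_n)\to(X,a)$ almost surely.

By Lemma \ref{lemup} and Fatou's lemma, $X$ almost surely has no point at any given location, and
\begin{equation}\label{mom}
\sup_x\|X([x,x+1])\|_q\leq C_q .
\end{equation}
This proves (G1). Define $S$ from $(X,a)$ by the same formula as $S_n$. By \eqref{tails}, $S_n(z)\to S(z)$ in probability, so Lemma \ref{lemlaw} gives
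\begin{equation}\label{Slaw}
\|S(x+iy)+i\pi\|_q\leq C_q\frac{\log y}y,\qquad x\in\R,\ y\geq2 .
\end{equation}

\subsection{The discrepancy}
For $R\geq2$ we have
$$-\frac1\pi\operatorname{Im}\int_0^RS(t+2i)\,dt=\sum_{s\in X}\psi(s),\qquad\psi(s)=\int_0^RP_{s+2i}(t)\,dt .$$
If $d$ is the distance from $s$ to $\{0,R\}$, then $|\psi(s)-\mathbf 1_{(0,R]}(s)|\leq C\min\{(1+d)^{-1},Rd^{-2}\}$. By \eqref{mom}, the sum therefore differs from $X((0,R])$ by at most $C_q\log R$ in $L^q$.

In the integral of $S+i\pi$ from $2i$ to $R+2i$, deform the path so that it passes through $iR$ and $R+iR$. By \eqref{Slaw}, this integral is at most $C_q\log^2R$ in $L^q$. The same argument applies on the negative axis, so $\|D(t)\|_q\leq C_q\log^2|t|$ for $|t|\geq2$. In particular $\E\sum_{k\in\mathbb Z}|D(k)|^8/(1+|k|)^2<\infty$. Since $D(t)+t$ is monotone, (G2) holds with $\alpha=1/4$.

By (G2) and integration by parts,
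$$\widetilde S(z):=\sum_{s\in X}\frac1{z-s}=-i\pi-\int\frac{D(t)}{(z-t)^2}\,dt,$$
so $\widetilde S(iy)\to-i\pi$ as $y\to\infty$. The difference $S-\widetilde S$ does not depend on $z$, and by \eqref{Slaw} it must vanish. In other words,
\begin{equation}\label{aident}
a=-\sum_{s\in X}\frac s{1+s^2}.
\end{equation}

\subsection{The DLR equation}
Fix $J=(-R,R)$. Given the points of $X_n$ outside $J$, the $k=X_n(J)$ points inside have a law $\gamma_n$ proportional to
$$\prod_{j<l}|s_j-s_l|^\beta\prod_{j=1}^k\Theta_n(s_j)^\beta\,\omega_n(ds_j),\qquad\Theta_n(s)=e^{U_n(0)-U_n(s)}\prod_{y\in X_n\setminus J}\Big|1-\frac sy\Big| .$$
By \eqref{lin2} and the definition of $a_n$, uniformly in $s\in J$,
$$\log\Theta_n(s)=\sum_{y\in X_n\setminus J}\Big(\log\Big|1-\frac sy\Big|+\frac{sy}{1+y^2}\Big)+s\Big(a_n+\sum_{y\in X_n\cap J}\frac y{1+y^2}\Big)+o(1).$$
Almost surely $X$ has no point at $\pm R$. So by \eqref{tails} and \eqref{aident}, $\Theta_n(s)\to\prod_{y\in X\setminus J}|1-s/y|$ uniformly on $J$, in probability. Also $X_n(J)=X(J)$ eventually, and $\omega_n$ tends to Lebesgue measure in total variation on $J$. If $\gamma$ denotes the law in (G3), it follows that
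$$\|\gamma_n-\gamma\|_{\rm TV}\to0\quad\text{in probability}.$$

Let $\Phi_1$ be a bounded continuous function of the configuration in $J$. Let $\Phi_2$ be a bounded continuous function of the exterior configuration and of the number of points in $J$. Passing to the limit in $\E[\Phi_1(X_n)\Phi_2(X_n)]=\E[\gamma_n(\Phi_1)\Phi_2(X_n)]$ proves (G3). Finally, the law of $X_n\cap J$ is $\E\gamma_n$. It converges in total variation to $\E\gamma$, which is the law of $X\cap J$.\qed

\section{Translation invariance}

In this section we prove Lemma \ref{lemtr}. From here on, constants may depend on the processes under consideration.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\phi(x)=\chi(\log|x|/\log R)$, with $\phi(0)=1$, and let
$$d(x,y)=\frac{\phi(x)-\phi(y)}{x-y},\qquad d(x,x)=\phi'(x).$$
Suppose that $|x|\leq|y|$, and write $\hat x=\max(|x|,R)$. Then $d(x,y)=0$ unless $|x|<R^2$ and $|y|>R$. In that case, since $\log s/(s-1)\leq Cs^{-3/4}$ for $s\geq1$,
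$$|d(x,y)|\leq\frac C{\log R}\cdot\frac{\log(|y|/\hat x)}{|y|-\hat x}\leq\frac C{\hat x^{1/4}|y|^{3/4}\log R}.$$
By (G1), $\E[X(I)X(I')]\leq C$ for all unit intervals $I,I'$. Summing over such pairs gives
\begin{equation}\label{cost}
\E\sum_{x,y\in X}d(x,y)^2\leq\frac C{\log^2R}\sum_{|k|\leq R^2+1}\frac1{\max(|k|,R)}\leq\frac C{\log R}.
\end{equation}

Fix $t\in\R$ and take $R$ so large that $|t\phi'|\leq1/2$. The maps $\psi_\pm(x)=x\pm t\phi(x)$ are diffeomorphisms, equal to the identity outside $J=(-2R^2,2R^2)$. By (G3) and a change of variables, the law of $\psi_\pm^{-1}(X)$ has a density $e^{H_\pm}$ with respect to the law of $X$, where
$$H_\pm=\sum_{x\in X}\log\big(1\pm t\phi'(x)\big)+\beta\sum_{x,y\in X,\ x<y}\log\big(1\pm t\,d(x,y)\big).$$
The terms of first order in $t$ cancel in the sum $H_++H_-$, and so
$$H_++H_-\geq-Ct^2\sum_{x,y\in X}d(x,y)^2 .$$
Since $\E e^{H_\pm}=1$, it follows from \eqref{cost} that
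$$\E\big(e^{H_+/2}-e^{H_-/2}\big)^2=2-2\,\E e^{(H_++H_-)/2}\leq\frac{Ct^2}{\log R}.$$
Thus the total variation distance between the laws of $\psi_+^{-1}(X)$ and $\psi_-^{-1}(X)$ tends to zero as $R\to\infty$. On any fixed bounded interval these configurations equal $X-t$ and $X+t$ once $R$ is large. So $X-t$ and $X+t$ have the same law for every $t$, which proves the lemma.\qed

\section{Proof of Lemma \ref{lemuniq}}

Let $X$ and $X^*$ be independent processes satisfying (G1)--(G3), with a common exponent $\alpha$. A star will denote objects attached to $X^*$. Both processes are simple by (G3) and stationary by Lemma \ref{lemtr}. They have intensity one by (G1) and (G2).

Label the points of $X$ increasingly, with $x_0\leq0<x_1$. For an integer $N$, put
$$\ell=x_{N+1},\qquad b=\ell/N,\qquad\xi=(x_1/b,\dots,x_N/b).$$
Condition on all the points other than $x_1,\dots,x_N$. Apply (G3) with $J=(-R,R)$ on the event $\{\ell<R\}$, and let $R\to\infty$. We find that the conditional law $\Gamma$ of $\xi$ has density
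$$h(\xi)\propto\prod_{j<l}(\xi_l-\xi_j)^\beta\prod_{j=1}^Ne^{-\beta W(\xi_j)}\qquad\text{on }\Omega=\{0<\xi_1<\dots<\xi_N<N\},$$
where
$$W'(s)=-b\sum_{j\notin[1,N]}\frac1{bs-x_j}.$$
In particular $W$ is convex on $(0,N)$.

We will show that exchanging $\xi$ and $\xi^*$ costs only $e^{o(N)}$, while averages over the gaps are concentrated at exponential speed $N$.

\subsection{Exchanging the two configurations}
Define
$$\Delta=\sum_{j=1}^N\Big((W-W^*)(\xi_j)-(W-W^*)(\xi_j^*)\Big),$$
so that
\begin{equation}\label{exch}
h(\xi)h^*(\xi^*)=e^{-\beta\Delta}\,h(\xi^*)h^*(\xi).
\end{equation}

\begin{lem}\label{lemDelta}
Let $2\alpha<\vartheta<1$. There is a sequence of values $N\to\infty$ along which $\mathbb P(|\Delta|>N^\vartheta)\to0$.
\end{lem}

\begin{proof}
In this proof the constants implied by $O(\cdot)$ are random, almost surely finite, and independent of $N$ and $s$. By (G2), $b=1+O(N^{\alpha-1})$. The counting function $\mathcal N(s)=\#\{j:\xi_j\leq s\}$ equals $X((0,bs])=s+O(N^\alpha)$ for $0<s<N$.

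For $0<x<\ell$, we write $X=dt+dD$ outside $(0,\ell)$ and integrate by parts:
\begin{align*}
\sum_{j\notin[1,N]}\frac1{x-x_j}&=\log\frac{\ell-x}x+\frac{D(\ell-)}{\ell-x}-\int_{\R\setminus(0,\ell)}\frac{D(t)}{(x-t)^2}\,dt\\
&=\log\frac{\ell-x}x+O\Big(\frac{N^\alpha}x+\frac{N^\alpha}{\ell-x}\Big).
\end{align*}
Since $|\log\frac s{N-s}|\leq\frac Ns+\frac N{N-s}$, this gives
$$W'(s)=\log\frac s{N-s}+O\Big(\frac{N^\alpha}s+\frac{N^\alpha}{N-s}\Big).$$
The same holds for $W^*$, so the main terms cancel in
$$\Delta=\int_0^N(W-W^*)'(s)\big(\mathcal N^*(s)-\mathcal N(s)\big)ds .$$
Consider the event that all the coordinates of $\xi$ and $\xi^*$ lie in $[\frac1{2N},N-\frac1{2N}]$. On this event $\mathcal N^*-\mathcal N$ vanishes outside that interval, and so $\Delta=O(N^{2\alpha}\log N)$.

It remains to choose $N$ so that this event has probability tending to one. The left endpoint causes no difficulty, because $x_1>0$ does not depend on $N$. By stationarity and simplicity, the expected number of $x_j\in(0,3M]$ with $x_{j+1}-x_j<1/M$ is $o(M)$. Also $\mathbb P(x_{2M}>3M)\to0$. Hence
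$$\frac1M\sum_{N=M}^{2M}\Big(\mathbb P\big(x_{N+1}-x_N<1/N\big)+\mathbb P\big(x^*_{N+1}-x^*_N<1/N\big)\Big)\to0,$$
and we choose $N\in[M,2M]$ minimizing the summand.
\end{proof}

\subsection{Concentration}
Fix $k\geq1$ and a Lipschitz function $f$ on $[0,\infty)^k$ with compact support. For $\xi\in\Omega$ put $g_j=\xi_{j+1}-\xi_j$ and
$$\Phi(\xi)=\frac1N\sum_{j=1}^{N-k}f(g_j,\dots,g_{j+k-1}).$$

\begin{lem}\label{lemconc}
Let $a\in\R$ and $\varepsilon>0$, and put $A=\{\Phi\leq a\}$ and $B=\{\Phi\geq a+\varepsilon\}$. Then $\Gamma(A)\Gamma(B)\leq e^{-c\varepsilon^2N}$, where $c>0$ depends only on $f$ and $\beta$.
\end{lem}

\begin{proof}
For $\xi,\xi'\in\Omega$, let $r_j=|g_j-g_j'|/(g_j+g_j')$. We claim that
$$|f(g_j,\dots,g_{j+k-1})-f(g'_j,\dots,g'_{j+k-1})|\leq C(r_j+\dots+r_{j+k-1}).$$
If one of these $r_l$ is at least $1/2$, this holds because $f$ is bounded. Otherwise the two vectors have comparable coordinates. Then either both lie outside the support of $f$, or both are bounded and the Lipschitz condition applies. This proves the claim. By the Cauchy--Schwarz inequality, $\sum_jr_j^2\geq c\varepsilon^2N$ whenever $\xi\in A$ and $\xi'\in B$.

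Every term of $\log h$ is concave on the convex set $\Omega$. For the nearest neighbor terms we have, more precisely,
$$\log\frac{g_j+g_j'}2-\frac{\log g_j+\log g_j'}2=-\frac12\log(1-r_j^2)\geq\frac{r_j^2}2 .$$
Therefore, for $\xi\in A$ and $\xi'\in B$,
$$e^{-\beta c\varepsilon^2N/2}\,h\Big(\frac{\xi+\xi'}2\Big)\geq\sqrt{h(\xi)h(\xi')}.$$
The Pr\'ekopa--Leindler inequality states that if $h_0(\frac{\xi+\xi'}2)\geq\sqrt{h_1(\xi)h_2(\xi')}$ for all $\xi,\xi'$, then $\int h_0\geq(\int h_1\int h_2)^{1/2}$. Applying it with $h_1=h\mathbf 1_A$ and $h_2=h\mathbf 1_B$ gives the lemma.
\end{proof}

\subsection{Equality of the laws}
Let $\pi_N$ be the probability of the event $\{\xi\in A,\ \xi^*\in B,\ |\Delta|\leq N^\vartheta\}$, conditionally on both exterior configurations. Clearly $\pi_N\leq\Gamma(A)\Gamma^*(B)$. By \eqref{exch}, also $\pi_N\leq e^{\beta N^\vartheta}\Gamma(B)\Gamma^*(A)$. Multiplying these two bounds and using Lemma \ref{lemconc}, we get
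$$\pi_N^2\leq e^{\beta N^\vartheta-2c\varepsilon^2N}\to0 .$$
The function $\Phi$ is bounded, so for each $\varepsilon$ only finitely many values of $a$ need to be considered. By Lemma \ref{lemDelta} and symmetry, $\Phi(\xi)-\Phi(\xi^*)\to0$ in probability along the chosen sequence. Hence $\E\Phi(\xi)-\E\Phi(\xi^*)\to0$ along it.

On the other hand, $b\to1$ almost surely and $X((0,N])/N\to1$ in $L^1$. So $\Phi(\xi)$ differs by $o(1)$ in $L^1$ from
$$\frac1N\sum_{x_j\in(0,N]}f(x_{j+1}-x_j,\dots,x_{j+k}-x_{j+k-1}).$$
By stationarity, the mean of this sum is exactly the Palm expectation of $f$ evaluated on $k$ consecutive gaps. These expectations thus agree for $X$ and $X^*$, for all $k$ and $f$. Under the Palm measure the gaps form a stationary sequence, so the two Palm measures coincide. The Palm measure determines the law of a stationary process that is almost surely nonempty \cite[Chapters 9 and 10]{LP}. Hence $X$ and $X^*$ have the same law.\qed

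\section{Proof of the main results}

By Lemmas \ref{lemlim} and \ref{lemuniq}, there is one process $X$ such that every sequence \eqref{model} satisfying (A1)--(A3) converges to $X$ locally in total variation. Moreover $X$ is the only process with properties (G1)--(G3). By Lemma \ref{lemred}, the process in Theorem \ref{thm1} converges to $X$.

The process in Theorem \ref{thm2} is the image of its stereographic version under maps that tend to the identity in $C^1$ on compact sets. By (G3), the points of $X$ in a bounded interval have a Lebesgue density given their number. Such maps therefore preserve local convergence in total variation to $X$, and the process in Theorem \ref{thm2} also converges to $X$.

Taking $\mu=d\theta$ shows that $X$ is the local limit of C$\beta$E, which is $\Sine$ \cite{KS}. This proves Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

For Corollary \ref{cor}, note that the first $k+1$ positive points of $X$ lie in $(0,R)$ with probability tending to one as $R\to\infty$. The statement about gaps then follows from local convergence in total variation. The statement about correlation measures follows as well, because by Lemma \ref{lemup} all moments of the number of points in a bounded interval stay bounded.\qed

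\end{document}
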